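\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\def\AA{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\calO{\mathcal{O}}
\def\calK{\mathcal{K}}
\def\bH{\mathbf{H}}
\def\bh{\mathbf{h}}
\def\gotha{\mathfrak{a}}
\def\gothb{\mathfrak{b}}
\def\gothc{\mathfrak{c}}
\def\gothm{\mathfrak{m}}
\def\gothn{\mathfrak{n}}
\def\gothu{\mathfrak{u}}
\newcommand{\crys}{\mathrm{cr}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\DeclareMathOperator{\GL}{GL}
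\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}
\title{Local-global compatibility at $p$ for torsion in the cohomology of Bianchi groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an imaginary quadratic field and $p\geq 7$ a prime that splits in $F$. Under the Taylor--Wiles hypothesis, we prove that the Galois representations attached to the integral cohomology of Bianchi groups, torsion included, are potentially semistable at $p$ with the predicted weights and inertial type. No nilpotent ideal is needed. In particular they are finite flat for constant coefficients and level prime to $p$. We deduce an integral $R=\TT$ theorem over $F$, and the weight part of Serre's conjecture over $F$ for representations that are generic at $p$.
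\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the behaviour at $p$ of the Galois representations attached to $p$-power \emph{torsion} classes in the cohomology of Bianchi groups. These representations were constructed by Scholze \cite{Sch} (see also \cite{NT,CGH}). Calegari and Geraghty conjectured that they are finite flat at $p$ when the level is prime to $p$ \cite[Conjecture A]{CG}, and their $R=\TT$ theorem over imaginary quadratic fields is conditional on that conjecture. For general weights the expected statement is phrased in terms of Kisin's deformation rings (cf.\ \cite[Conjecture 5.1.12]{GN}).

Let $F$ be an imaginary quadratic field and let $p\geq7$ be a prime that splits as $v\bar v$ in $F$. Let $\calO$ be the ring of integers of a sufficiently large finite extension $E$ of $\QQ_p$, with uniformizer $\varpi$ and residue field $k$. Throughout the paper we fix a continuous representation $\bar\rho:G_F\to\GL_2(k)$, and we assume that
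\begin{equation}\tag{TW}
\bar\rho|_{G_{F(\zeta_p)}}\text{ is absolutely irreducible.}
\end{equation}
Let $S$ be a finite set of primes containing $p$, the primes that ramify in $F$, and the primes above which $\bar\rho$ ramifies. Let $K=\prod_wK_w\subseteq\GL_2(\widehat\calO_F)$ be an open subgroup which is maximal at $p$ and outside $S$, and let $X_K$ be the corresponding Bianchi orbifold. A \emph{coefficient module} is a finitely generated $\calO$-module $\sigma$ with a continuous action of $K_p=K_v\times K_{\bar v}$. It records both the weight and the level at $p$. The representation $\bar\rho$ determines a maximal ideal $\gothm$ of the Hecke algebra away from $S$, and we write $\TT(K,\sigma)$ for the image of that algebra in $\End_\calO(\bigoplus_iH^i(X_K,\sigma)_\gothm)$. It carries a deformation $\rho$ of $\bar\rho$.

A \emph{type} $t$ consists of a pair of distinct Hodge--Tate weights, an inertial type, and one of the conditions ``potentially crystalline'' or ``potentially semistable''. For $w\mid p$ it determines a locally algebraic representation $\sigma(t)$ of $K_w=\GL_2(\ZZ_p)$, and a quotient $R_w(t)$ of the universal lifting ring $R_w$ of $\bar\rho|_{G_{F_w}}$ (cf.\ \S\ref{S:types}).

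Over a CM field with maximal totally real subfield $F^+$, compatibility at $p$ for torsion classes was proved modulo a nilpotent ideal in \cite{ACC} in the Fontaine--Laffaille case. It was extended to all crystalline weights by Caraiani and Newton \cite{CN}, and to potentially semistable types by Hevesi \cite{Hev1}. These arguments move a class to the middle degree of a unitary Shimura variety with the help of \emph{other} $p$-adic places of $F^+$. Thus at a place $u\mid p$ of $F^+$, \cite[Theorem 1.3]{CN} requires a second place $u'\mid p$ such that
\begin{equation}\tag{D}
\sum_{u''\mid p,\ u''\neq u,u'}[F^+_{u''}:\QQ_p]\ \geq\ \tfrac12[F^+:\QQ].
\end{equation}
As noted there, this excludes imaginary quadratic fields. They are also excluded from the recent work \cite{Iv} on completed cohomology. For automorphic representations (D) can be arranged by solvable base change, and compatibility up to semisimplification is now known over all CM fields \cite{AHTW}. No such base change is known for classes modulo $\varpi^m$.

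We prove the following.

\begin{theorem}\label{T:main}
Let $w\mid p$ and let $t$ be a type. Let $\sigma$ be a coefficient module whose restriction to $K_w$ is a subquotient of a lattice in a finite direct sum of copies of $\sigma(t)$. Then the map $R_w\to\TT(K,\sigma)$ classifying $\rho|_{G_{F_w}}$ factors through $R_w(t)$.
\end{theorem}

For $\sigma=\calO$ or $\calO/\varpi^m$, this says that the finite quotients of $\rho^\vee|_{G_{F_w}}$ come from finite flat group schemes. For the applications, put $W_\lambda=\mathrm{Sym}^{\lambda_1-\lambda_2}\calO^2\otimes\det^{\lambda_2}$ for a weight $\lambda=(\lambda_1\geq\lambda_2)$. Let $W_{\lambda,\mu}$ be the coefficient module $W_\lambda\otimes W_\mu$.

\begin{theorem}\label{T:RT}
Suppose that $\lambda_1-\lambda_2\leq p-3$ and $\mu_1-\mu_2\leq p-3$, that $H^0(F_w,\ad\bar\rho(1))=0$ for all $w\nmid p$ above $S$, and that $\TT(K,W_{\lambda,\mu})\neq0$. Let $R$ be the universal ring for deformations of $\bar\rho$ that are unramified outside $S$ and Fontaine--Laffaille of weight $\lambda$ at $v$ and $\mu$ at $\bar v$. Then $R\to\TT(K,W_{\lambda,\mu})$ is an isomorphism, and $H^2(X_K,W_{\lambda,\mu})_\gothm$ is a free $R$-module.
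\end{theorem}

A \emph{Serre weight} is a representation $W_\lambda/\varpi$ with $\lambda_1-\lambda_2\leq p-1$. Let $\mathcal W_w$ be the set of those for which $\bar\rho|_{G_{F_w}}$ has a crystalline lift with Hodge--Tate weights $\{\lambda_1+1,\lambda_2\}$.

\begin{theorem}\label{T:Serre}
Suppose that $\TT(K,\sigma)\neq0$ for some $\sigma$, and that $\bar\rho$ is generic at $v$ and $\bar v$ in the sense of \cite[\S2.1]{EGS}. Then for Serre weights $\sigma_v$ and $\sigma_{\bar v}$, we have $H^2(X_K,\sigma_v\otimes\sigma_{\bar v})_\gothm\neq0$ if and only if $\sigma_v\in\mathcal W_v$ and $\sigma_{\bar v}\in\mathcal W_{\bar v}$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item We never assume that $\bar\rho$ has an automorphic lift. Theorem~\ref{T:RT} applies in particular when the localized cohomology is finite.
\item We do not treat primes $p$ that are inert or ramified in $F$. The proof varies the weight at $\bar v$ while keeping it fixed at $v$.
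\item The conjecture in \cite{CG} also prescribes the ramification of $\rho$ away from $p$. We do not prove that part in general, and this is the reason for the hypothesis at $w\nmid p$ in Theorem~\ref{T:RT}.
\end{enumerate}
\end{remark}

\subsection{Sketch of the argument modulo $p$}
Let $F'$ be the compositum of $F$ with a cyclic field of degree $p$ in which $p$ splits completely. Then $F'$ satisfies (D). For suitable levels, $X_K$ is the fixed locus of $\Gal(F'/F)$ on a locally symmetric space for $\GL_2/F'$. The Smith theory of Treumann and Venkatesh \cite{TV} therefore transports the theorem of \cite{CN} from $F'$ to $F$. This gives information only modulo $\varpi$ and modulo a nilpotent ideal, but the exponent of that ideal is independent of the level (Proposition~\ref{P:smith}).

\subsection{Sketch of the proof of Theorem~\ref{T:main}}
We patch $H^2(X_K,\sigma)_\gothm$ to a module $M_\infty(\sigma)$ as in \cite{CG}. Annihilation by a bounded power of an ideal is enough to bound the dimension of a patched module; this technique is used by Emerton, Reduzzi and Xiao \cite[\S5]{ERX} for Hilbert modular surfaces. Our bound is on the special fiber, and it shows that $M_\infty(L)$ is $\calO$-flat for every locally algebraic lattice $L$ (Proposition~\ref{P:flat}). We may then invert $p$.

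Next we fix the type at $v$ and take the weight at $\bar v$ to be large. For such weights, Kostant's theorem places $H^2(X_K,L)_\gothm$ in the middle cohomology of $\mathrm U(2,2)$ for \emph{one} lattice $L$, without any auxiliary place. This is a form of the degree shifting of \cite[\S4.3]{ACC}. We have no control over $L$, and the resulting condition at $v$ mixes the weights at $v$ and $\bar v$. Both defects disappear on the generic fiber of $M_\infty(L)$ (Proposition~\ref{P:generic}). Finally, every finite representation of $K_{\bar v}$ is a quotient of a lattice in a sum of these large weights, and $H^2$ is right exact.

\subsection{Organization of the paper}
Section~\ref{Sec:2} collects facts on Bianchi cohomology and deformation rings. Section~\ref{Sec:3} contains the argument modulo $p$, and Section~\ref{Sec:4} the comparison with $\mathrm U(2,2)$. In Section~\ref{Sec:5} we patch and prove the three theorems.

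\section{Cohomology of Bianchi groups and deformation rings}\label{Sec:2}

\subsection{Setup}
We follow the normalizations of \cite{ACC}. Frobenius elements are geometric and correspond to uniformizers under $\Art$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$, and $\rec^T$ is the Tate normalization of the local Langlands correspondence. We write $G_w$ for $G_{F_w}$ and $c$ for complex conjugation. Our assertions are insensitive to finite extensions of $E$, and we enlarge $E$ without comment.

The letter $n$ denotes a sufficiently divisible integer whose set of prime factors is $S\setminus\{p\}$, and $K(n)$ is the principal congruence subgroup of level $n$. Put
\[
\TT^S=\calO[T_{w,1},T_{w,2}^{\pm1}: w\text{ not above }S],\qquad P_w(X)=X^2-T_{w,1}X+q_wT_{w,2},
\]
where $q_w$ is the norm of $w$. The ideal $\gothm$ is defined by $P_w(X)\equiv\det(X-\bar\rho(\Frob_w))$. Let $R_S$ be the universal deformation ring of $\bar\rho$ as a representation of $G_{F,S}$, and let $\rho$ be the universal deformation.

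\subsection{Cohomology}\label{S:coh}
We have $X_K=\GL_2(F)\backslash(\mathbb H^3\times\GL_2(\AA_{F,f})/K)$. Its isotropy groups have order prime to $p$, and we use orbifold cohomology. Set
\[
H(K,\sigma):=H^2(X_K,\sigma)_\gothm .
\]
This module does not change when $S$ is enlarged. We use the following facts (cf.\ \cite[\S\S2.2--2.4]{ACC}).
\begin{enumerate}
\item[(H1)] $H^i(X_K,\sigma)_\gothm=H^i_c(X_K,\sigma)_\gothm$, and this vanishes for $i\neq1,2$. Hence $H(K,\sigma)$ is right exact in $\sigma$. As $X_K$ has $p$-cohomological dimension $2$, the trace $H(K',\sigma)\to H(K,\sigma)$ is surjective for $K'\subseteq K$.
\item[(H2)] For finite $\sigma$, the Pontryagin dual of $H^1(X_K,\sigma)_\gothm$ is the module $H(K,\sigma^\vee)$ formed with $\bar\rho^\vee\epsilon^{-1}$ in place of $\bar\rho$. On Hecke operators this duality corresponds to $\rho\mapsto\rho^\vee\epsilon^{-1}$.
\item[(H3)] There is a surjection $R_S\to\TT(K,\sigma)$ taking $\det(X-\rho(\Frob_w))$ to $P_w(X)$. For constant coefficients and small level (arbitrary at $p$) this is \cite[Theorem 1.1.6]{CGH}. The general case follows from (H1), (H2) and a passage to the limit.
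\item[(H4)] On $H(K,\sigma)$, the character $(\epsilon\det\rho)\circ\Art$ agrees on $\AA_{F,f}^{p,\times}$ with the action of the center. On $(\calO_F\otimes\ZZ_p)^\times$ it agrees with the inverse of the action of the center on $\sigma$. Indeed these two actions define a character of $\AA_{F,f}^\times/F^\times$ whose value at a uniformizer is $T_{w,2}$ for almost all $w$.
\item[(H5)] A \emph{locally algebraic lattice} is a $K_p$-stable lattice in a finite direct sum of tensor products of algebraic and smooth finite-dimensional representations. For such a lattice $L$, the cohomology $H^*(X_K,L)_\gothm[1/p]$ is cuspidal, so it has equal dimensions in degrees $1$ and $2$. The same equality of dimensions therefore holds for $H^*(X_K,L/\varpi)_\gothm$.
\end{enumerate}

\subsection{Types and local deformation rings}\label{S:types}
A type is a triple $t=(\lambda,\tau,*)$, where $\lambda$ is a weight, $\tau$ is a two-dimensional inertial type for $\QQ_p$, and $*\in\{\crys,\st\}$. The two choices of $*$ give the same objects unless $\tau$ is scalar, so we allow $*=\crys$ only for scalar $\tau$.

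An irreducible smooth representation of $\GL_2(\ZZ_p)$ is \emph{typical} for $\tau$ if it occurs in some irreducible smooth representation of $\GL_2(\QQ_p)$, and only in those of inertial type $\tau$. By Henniart \cite{Hen}, a non-scalar $\tau$ has a unique typical representation $\sigma^\st(\tau)$. For $\tau=\psi\oplus\psi$ there are two, namely $\sigma^\crys(\tau)=\psi\circ\det$ and $\sigma^\st(\tau)=\mathrm{St}\otimes\psi\circ\det$. Only the second occurs in a twist of the Steinberg representation. We put
\[
\sigma(t):=W_\lambda\otimes_\calO\sigma^*(\tau)^\vee .
\]

By Kisin \cite{Ki}, there is a unique $\calO$-flat quotient $R_w(t)=R_w/J_w(t)$ with the following property. A map from $R_w$ to a finite $E$-algebra factors through $R_w(t)$ if and only if the associated representation is potentially semistable (potentially crystalline if $*=\crys$) with Hodge--Tate weights $\{\lambda_1+1,\lambda_2\}$ and inertial type $\tau$. The ring $R_w(t)$ is zero or equidimensional of relative dimension $5$ over $\calO$. We abbreviate the type $(\lambda,1,\crys)$ to $\lambda$. For $w\nmid p$ the lifting ring $R_w$ is $\calO$-flat of relative dimension $4$ \cite[Theorem 2.5]{Sho}.

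A representative of $\rho$ gives maps $R_w\to R_S$. All the ideals of lifting rings that we consider define conditions which are invariant under conjugation. So it makes sense to say that such an ideal annihilates an $R_S$-module, and it then also annihilates the corresponding framed module.

We need Taylor--Wiles primes that come in conjugate pairs.

\begin{lemma}\label{L:TW}
Let $r=1+\dim_kH^1(G_{F,S},\ad\bar\rho(1))$. For each $N\geq1$ there is a set $Q_N$ of $r$ primes $\ell\notin S$ such that:
\begin{enumerate}
\item each $\ell\in Q_N$ splits in $F$ and is $1$ modulo $p^N$, and $\bar\rho(\Frob_w)$ has distinct eigenvalues for both places $w\mid\ell$;
\item no nonzero class in $H^1(G_{F,S},\ad\bar\rho(1))$ is trivial at all the places above $Q_N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa$ be a cocycle, and let $F_\kappa/F$ be the Galois extension cut out by $\ad\bar\rho$, $\zeta_{p^N}$ and $\kappa$. As $p\geq7$, (TW) implies that $\bar\rho(G_{F(\zeta_p)})$ is enormous \cite[\S3.2]{GN}. The usual argument \cite[\S6.2]{ACC} gives $g\in G_{F(\zeta_{p^N})}$ such that $\bar\rho(g)$ has distinct eigenvalues and, if the class of $\kappa$ is nonzero, $\kappa(g)\notin(g-1)\ad\bar\rho(1)$. These properties depend only on the coset $gG_{F_\kappa}$. By the Chebotarev density theorem and induction, it suffices to find an element of this coset at which $\bar\rho^c$ also has distinct eigenvalues.

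Let $\Phi$ be the common projective image of $\bar\rho$ and $\bar\rho^c$, and let $\Phi_0\lhd\Phi$ be the projective image of $G_{F_\kappa}$ under $\bar\rho^c$. Suppose that $\Phi_0\neq1$. By Dickson's classification, either $p\nmid\#\Phi$, or $\mathrm{PSL}_2(k')\subseteq\Phi_0\subseteq\Phi\subseteq\mathrm{PGL}_2(k')$ up to conjugation, for a finite field $k'$. In both cases every coset of $\Phi_0$ contains a nontrivial element of order prime to $p$, and we are done.

Suppose that $\Phi_0=1$. Then $\ad\bar\rho^c$ factors through $\Gal(F_\kappa/F)$. It is trivial on the normal $p$-subgroup $\Gal(F_\kappa/F(\ad\bar\rho,\zeta_p))$, because $\bar\rho^c$ is irreducible. So on $G_{F(\zeta_p)}$ we have $\ker\ad\bar\rho\subseteq\ker\ad\bar\rho^c$. These two subgroups are conjugate under $c$, hence equal. Therefore $\bar\rho(g)$ and $\bar\rho^c(g)$ have the same projective order, and $g$ itself will do.
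\end{proof}

\section{Compatibility modulo $p$ up to a nilpotent ideal}\label{Sec:3}

This section is devoted to the following statement.

\begin{proposition}\label{P:smith}
Let $\lambda$ and $\mu$ be weights. There is an integer $e$, independent of $S$ and $K$, such that $J_v(\lambda)^e$ and $J_{\bar v}(\mu)^e$ annihilate $H(K,W_{\lambda,\mu}/\varpi)$.
\end{proposition}

The method is that of \cite{TV}. We give the details, since we need it for Hecke algebras and not only for systems of eigenvalues.

\subsection{An auxiliary CM field}\label{S:aux}
Fix a prime $\ell_0$ as in Lemma~\ref{L:TW}(1). Fix a prime $\ell_1$ that splits completely in $F(\zeta_p,p^{1/p},\ell_0^{1/p})$ and above which $\bar\rho$ is unramified. Let $F'^+$ be the subfield of degree $p$ of $\QQ(\zeta_{\ell_1})$. Put $F'=FF'^+$ and $\Gamma=\Gal(F'/F)=\langle\gamma\rangle$.

The primes $p$ and $\ell_0$ split completely in $F'$. Since $F'/F$ is totally ramified above $\ell_1$, we have $\bar\rho(G_{F'})=\bar\rho(G_F)$. The prime $\ell_0$ shows that $\bar\rho|_{G_{F'}}$ is decomposed generic: at every place above it, no ratio of the two Frobenius eigenvalues equals $\ell_0$ in $k$. Condition (D) holds at every $p$-adic place of $F'^+$, because $p-2\geq p/2$.

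By (H1) we may assume that $\ell_1\in S$ and $K=K(n)$, and that the principal congruence subgroup $K'\subset\GL_2(\widehat\calO_{F'})$ of level $n$ is neat. Let
\[
X'=\GL_2(F')\backslash\big(D'\times\GL_2(\AA_{F',f})/K'\big),\qquad D'=\GL_2(\CC)^p/\mathrm U(2)^p\RR_{>0}.
\]
This is a manifold of dimension $4p-1$ with an action of $\Gamma$. Let $\sigma$ be the natural model of $W_{\lambda,\mu}/\varpi$ over $\FF_p$. Let $\sigma'=\sigma^{\otimes p}$, a representation of $K'_p=(K_p)^p$ on which $\Gamma$ acts by permuting the factors.

The hypotheses of \cite[Theorems 1.3 and 4.2.15]{CN} hold over $F'$, and we obtain the following.
\begin{enumerate}
\item[(CN)] Let $T'$ be the Hecke algebra of $H^*(X',\sigma'\otimes k)$ localized at $\bar\rho|_{G_{F'}}$. There is an ideal $I'\subset T'$ with $I'^\delta=0$, where $\delta$ depends only on $[F':\QQ]$, and a lift $G_{F'}\to\GL_2(T'/I')$ of $\bar\rho|_{G_{F'}}$ with Frobenius polynomials $P_{w'}(X)$ outside $S$. This lift kills $J_v(\lambda)$ at the places above $v$, and $J_{\bar v}(\mu)$ at the places above $\bar v$.
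\end{enumerate}

\begin{lemma}\label{L:fixed}
The fixed locus of $\Gamma$ on $X'$ is $X_K$.
\end{lemma}
\begin{proof}
The group $\GL_2(F')$ acts freely on $D'\times\GL_2(\AA_{F',f})/K'$, and $H^1(\Gamma,\GL_2(F'))$ is trivial. Hence $X'^\Gamma$ is the quotient of $D'^\Gamma\times(\GL_2(\AA_{F',f})/K')^\Gamma$ by $\GL_2(F)$. As $D'=(\mathbb H^3)^p\times\RR^p/\RR$, we have $D'^\Gamma=\mathbb H^3$.

The set $H^1(\Gamma,K'_\ell)$ is trivial for every prime $\ell$. For $\ell\in S\setminus\{p\}$ this is because $K'_\ell$ is a pro-$\ell$ group. For the other $\ell$ it follows from \'etale descent, since $K'_\ell$ is maximal and $F'/F$ is unramified above $\ell$. Thus $(\GL_2(\AA_{F',f})/K')^\Gamma=\GL_2(\AA_{F,f})/K$.
\end{proof}

Let $\mathcal H$ and $\mathcal H'$ be the spherical Hecke algebras of $\GL_2/F$ and $\GL_2/F'$ away from $S$, with coefficients in $\FF_p$. Define $\BC:\mathcal H'\to\mathcal H$ by sending $T_{w',i}$ to $T_{w,i}$ if the place $w$ below $w'$ splits in $F'$, and to $T_{w,i}^p$ if it is inert. In characteristic $p$ we have $\tr(A^p)=\tr(A)^p$. So if a representation of $G_F$ over an $\mathcal H$-algebra has Frobenius polynomials $P_w$, then its restriction to $G_{F'}$ has Frobenius polynomials $\BC(P_{w'})$.

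\begin{lemma}\label{L:smith}
If $h\in\mathcal H'$ annihilates $H^*(X',\sigma')$ and $\BC(h)$ annihilates $H^0(X_K,\sigma)$, then $\BC(h)^{4p+1}$ annihilates $H^2(X_K,\sigma)$.
\end{lemma}
\begin{proof}
Let $\Br:\mathcal H'^\Gamma\to\mathcal H$ be restriction of functions. It is a ring homomorphism, because in a convolution sum the cosets not fixed by $\Gamma$ fall into orbits of size $p$. Put $\Nm(h)=\prod_i\gamma^i(h)$. The map $\Br\circ\Nm$ is multiplicative. It is also additive, since $\Nm(h+h')-\Nm(h)-\Nm(h')$ has the form $\sum_i\gamma^i(h'')$, which $\Br$ kills. For split $w$, the function $\Br\Nm(T_{w',i})$ is the pointwise $p$th power of the characteristic function $T_{w,i}$. For inert $w$ it is $\Br(T_{w',i})^p=T_{w,i}^p$. Hence $\Br\circ\Nm=\BC$.

Let $C^\bullet$ be the singular cochain complex of $X'$ with coefficients in $\sigma'$. A cochain is a $\sigma'$-valued function $f(s,g)$ of a singular simplex $s$ of $D'$ and of $g\in\GL_2(\AA_{F',f})$, invariant under $\GL_2(F')$ and equivariant under $K'$. The algebra $\mathcal H'^\Gamma$ acts on $C^\bullet$, commuting with $\Gamma$, by $(hf)(s,g)=\sum_yh(y)f(s,gy)$.

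Each $C^i$ is a product of trivial and free $\FF_p[\Gamma]$-modules, so its Tate cohomology groups $\widehat H^j(\Gamma,C^i)$ are naturally identified for all $j$. Only the simplices in the fixed locus contribute to them. Moreover $x\mapsto x^{\otimes p}$ is an isomorphism $\sigma\cong\widehat H^0(\Gamma,\sigma')$. By Lemma~\ref{L:fixed} we get
\[
\widehat H^j(\Gamma,C^\bullet)=C^\bullet(X_K,\sigma).
\]
Suppose that $f$, $s$, $g$ and $h$ are fixed by $\Gamma$. Then a free orbit of cosets $y$ contributes a norm to $(hf)(s,g)$. Hence $\mathcal H'^\Gamma$ acts on the right hand side through $\Br$.

An equivariant triangulation of $X'$ shows that $C^\bullet$ is $\Gamma$-equivariantly homotopy equivalent to a complex in degrees $[0,4p-1]$. Let $\mathcal T^*$ be the Tate hypercohomology of that bounded complex. There are two convergent spectral sequences
\[
\widehat H^j(\Gamma,H^i(X',\sigma'))\Longrightarrow\mathcal T^{i+j},\qquad E_2^{i,j}=H^i(X_K,\sigma)\Longrightarrow\mathcal T^{i+j}.
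\]
From the second page on they are functorial in the homotopy category, so they are $\mathcal H'^\Gamma$-equivariant. For $h$ as in the lemma, the first shows that $\Nm(h)^{4p}$ annihilates $\mathcal T^2$. The second is concentrated in $0\leq i\leq2$, so it gives an exact sequence $H^0(X_K,\sigma)\to H^2(X_K,\sigma)\to\mathcal T^2$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{P:smith}}
Let $T$ be the image of $R_S$ in $\End(H(K,\sigma\otimes k))$, which we may assume to be nonzero. Let $\gothn\subset\mathcal H'$ be the preimage under $\BC$ of the maximal ideal of $T$. Since $\bar\rho|_{G_{F'}}$ is absolutely irreducible, $H^0(X_K,\sigma)_\gothn=0$. So there is $u\in\mathcal H'\setminus\gothn$ that annihilates $H^0(X_K,\sigma)$, as well as the localizations of $H^*(X',\sigma')$ at all other maximal ideals.

Let $h$ annihilate $H^*(X',\sigma')_\gothn$. Lemma~\ref{L:smith} applied to $uh$ gives $\BC(h)^{4p+1}=0$ in $T$. Let $I\subset T$ be the ideal generated by all such $\BC(h)$. As $T$ has characteristic $p$ and $p^2\geq4p+1$, every $x\in I$ satisfies $x^{p^2}=0$.

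The map $\BC$ induces $T'\to T/I$. Let $I_1\subset T$ be the preimage of the ideal generated by the image of $I'$. Every $x\in I_1$ satisfies $x^{\delta p^2}=0$. Over $T/I_1$, the lift in (CN) and $\rho|_{G_{F'}}$ have the same Frobenius polynomials, so they are conjugate by Carayol's lemma. As $p$ splits completely in $F'$, the ideals $J_v(\lambda)$ and $J_{\bar v}(\mu)$ map into $I_1$. They are finitely generated and do not depend on $S$ or $K$, so the proposition follows.\qed

\section{Non-parallel weights and the cohomology of $\mathrm U(2,2)$}\label{Sec:4}

\subsection{Recollections on the unitary group}\label{S:unitary}
Let $\widetilde G$ be the quasi-split unitary group in four variables for $F/\QQ$, as in \cite[\S2.2]{ACC}. Its Siegel parabolic is $P=GU$, with $G=\mathrm{Res}_{F/\QQ}\GL_2$ and $U$ abelian of dimension $4$. For a split prime $\ell=ww^c$, we identify $\widetilde G(\QQ_\ell)$ with $\GL_4(F_w)$. Then $\GL_2(F_w)$ is the lower diagonal block, and $\GL_2(F_{w^c})$ maps to the upper block by an inverse transpose. Let $\widetilde X_n$ be the locally symmetric space of $\widetilde G$ of principal level $n$. It has real dimension $8$.

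Put $\rho^\dagger=\rho^{c,\vee}\epsilon^{-3}$. The unnormalized Satake transform $\widetilde\TT^S\to\TT^S$ from the spherical Hecke algebra of $\widetilde G$ corresponds to $\rho\mapsto\rho\oplus\rho^\dagger$. Let $\widetilde\gothm$ be the preimage of $\gothm$. Consider the condition
\begin{enumerate}
\item[(G)] there is a place $w_0$ above a split prime $\ell_0\notin S$, with $\ell_0\equiv1\bmod p$, such that $(\bar\rho\oplus\bar\rho^\dagger)(\Frob_{w_0})$ has four distinct eigenvalues.
\end{enumerate}

Let $\bh=(h_1>h_2>h_3>h_4)$ be integers with
\begin{equation}\label{E:CTG}
h_1+h_4\neq h_2+h_3 .
\end{equation}
Let $\widetilde W_\bh$ be the algebraic representation of $\GL_4$ over $E$ of highest weight $\bh-(3,2,1,0)$. By Kostant's theorem, $H^j(\gothu,\widetilde W_\bh)$ is the direct sum of the $W_{\lambda,\mu}[1/p]$ for which
\begin{equation}\label{E:kostant}
(3-\mu_2,\ 2-\mu_1,\ \lambda_1+1,\ \lambda_2)
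\end{equation}
is obtained from $\bh$ by a permutation of length $j$. By \eqref{E:CTG} all these weights satisfy $\lambda_1-\lambda_2\neq\mu_1-\mu_2$, so $G$ has no cuspidal cohomology in any of them.

Let $\theta$ be a finite-dimensional smooth representation of $\GL_4(\ZZ_p)$, and let $\widetilde L$ be a stable lattice in $\widetilde W_\bh\otimes\theta^\vee$. Assume (G) and put $\widetilde H_n=H^4(\widetilde X_n,\widetilde L)_{\widetilde\gothm}$. We use the following results.
\begin{enumerate}
\item[(U1)] $\widetilde H_n$ is $\calO$-torsion free and surjects onto $H^4(\partial\widetilde X_n,\widetilde L)_{\widetilde\gothm}$, where $\partial\widetilde X_n$ is the Borel--Serre boundary. This follows from the vanishing of the localized mod $\varpi$ cohomology $H^i$ for $i<4$ and $H^i_c$ for $i>4$. That vanishing is the theorem of Caraiani and Scholze \cite{CS}, in the form due to Koshikawa \cite[Theorem 1.3]{Ko}, which allows $F^+=\QQ$.
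\item[(U2)] After localization at $\widetilde\gothm$, the cohomology of $\partial\widetilde X_n$ is that of its Siegel stratum \cite[Theorem 2.4.2]{ACC}.
\item[(U3)] $\widetilde H_n[1/p]$ is cuspidal. This is shown in the proof of \cite[Theorem 2.4.11]{ACC}: an Eisenstein contribution at $\widetilde\gothm$ would come from a cusp form on $G$ of one of the weights \eqref{E:kostant}.
\item[(U4)] A cuspidal representation $\pi$ contributing to $\widetilde H_n$ has an associated semisimple representation $r_\pi:G_{F,S}\to\GL_4(\Qpbar)$. It is de Rham at $v$ with Hodge--Tate weights $\bh$. At every split place $w$, including $v$, its Frobenius-semisimple Weil--Deligne representation is $\rec^T(\pi_w)$ \cite[Theorem 2.3.3]{ACC}.
\end{enumerate}
In (U1) and (U2), the case of general $\widetilde L$ follows from that of constant coefficients at deeper level at $p$, by the Hochschild--Serre spectral sequence and Poincar\'e duality.

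Put $\QQ_{S'}=\prod_{\ell\in S\setminus\{p\}}\QQ_\ell$ and $\bH(\sigma)=\varinjlim_nH(K(n),\sigma)$. The latter is a smooth representation of $G(\QQ_{S'})$. Its invariants under a compact open subgroup of pro-order prime to $p$ are the cohomology at the corresponding level.

\begin{proposition}\label{P:subq}
In this situation, let $\sigma$ be a $K_p$-equivariant quotient of $H^2(U(\ZZ_p),\widetilde L)$. Then the unnormalized induction $\Ind_{P(\QQ_{S'})}^{\widetilde G(\QQ_{S'})}\bH(\sigma)$ is a $\widetilde\TT^S[\widetilde G(\QQ_{S'})]$-subquotient of $\varinjlim_n\widetilde H_n$. In particular $H(K(n),\sigma)$ is a $\widetilde\TT^S$-subquotient of $\widetilde H_n$.
\end{proposition}
\begin{proof}
In the limit over $n$, the cohomology of the Siegel stratum is induced from that of the locally symmetric spaces $X^P_n$ of $P$. Each $X_n^P$ is a torus bundle over $X_{K(n)}$. Its Leray spectral sequence
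\[
H^i\big(X_{K(n)},H^j(U(\ZZ_p),\widetilde L)\big)\Longrightarrow H^{i+j}(X_n^P,\widetilde L)
\]
is equivariant for the Satake transform (cf.\ \cite[\S4.2]{ACC}, \cite[\S4.1]{CN}). A maximal ideal of $\TT^S$ which lies over $\widetilde\gothm$ and occurs on the left is non-Eisenstein, since $\bar\rho\oplus\bar\rho^\dagger$ has no constituent of dimension one. So after localization at $\widetilde\gothm$ only the columns $i=1,2$ survive, and the spectral sequence degenerates.

Thus $H(K(n),H^2(U(\ZZ_p),\widetilde L))$ embeds in $H^4(X_n^P,\widetilde L)_{\widetilde\gothm}$. It surjects onto $H(K(n),\sigma)$ by (H1). The first assertion now follows from (U1) and (U2). For the second, take invariants under the principal congruence subgroup of $\widetilde G(\QQ_{S'})$ of level $n$, which is an exact functor, and evaluate at the identity.
\end{proof}

\subsection{Twisting}\label{S:twist}
Let $\chi:G_F\to\mu_{p-1}\subset\calO^\times$ be a character that is trivial on $G_v$ and $G_{\bar v}$, and enlarge $S$ to contain its ramification. Multiplication by $\chi\circ\Art\circ\det$ identifies the modules $\bH(\sigma)$ for $\bar\rho$ and for $\bar\rho\chi$. It replaces $\rho$ by $\rho\chi$, and it twists the action of $G(\QQ_{S'})$ accordingly.

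We can always choose $\chi$ so that $\bar\rho\chi$ satisfies (G). Indeed, take $\ell_0=w_0w_0^c$ as in Lemma~\ref{L:TW}(1), and take $\chi$ unramified above $\ell_0$ with $\chi(\Frob_{w_0^c})=1$. Then $\chi(\Frob_{w_0})$ has to avoid at most four values, and $p-1\geq6$. Such a $\chi$ exists by the Grunwald--Wang theorem. We may also prescribe it at finitely many further places of odd residue characteristic.

\subsection{Compatibility at Taylor--Wiles places}\label{S:centre}
Let $w\nmid p$ and let $\phi\in G_w$ be a Frobenius lift. In this subsection and the next proposition we extend scalars to the completed maximal unramified extension of $\calO$. By Helm and Moss \cite{HM}, the center of the category of smooth $\calO[\GL_m(F_w)]$-modules contains an element $z_\phi$ that acts on each irreducible $\Qpbar$-representation $\pi$ by $\tr\rec^T(\pi)(\phi)$.

The next statement is close to \cite[Theorem 3.1.1]{ACC}, which holds modulo a nilpotent ideal; see also \cite{Hev2}. We need it without that ideal.

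\begin{proposition}\label{P:away}
Let $w$ lie above an odd prime of $S\setminus\{p\}$ that splits in $F$, and let $\sigma$ be finite. Then $\tr\rho(\phi)$ acts on $\bH(\sigma)$ as $z_\phi$.
\end{proposition}
\begin{proof}
Fix $\bh$ satisfying \eqref{E:CTG} and a lattice $\widetilde L_0\subset\widetilde W_\bh$. Let $L_0\neq0$ be the torsion-free quotient of $H^2(U(\ZZ_p),\widetilde L_0)$. For $m$ large, $\sigma$ is a quotient of $L_0\otimes\Theta$, where $\Theta$ is a finite free $\calO[G(\ZZ/p^m)]$-module. As a representation of $P(\ZZ/p^m)$, the module $\Theta$ is a direct summand of its induction $\widetilde\Theta$ to $\GL_4(\ZZ/p^m)$. So $\sigma$ is a quotient of $H^2(U(\ZZ_p),\widetilde L_0\otimes\widetilde\Theta)$.

For a smooth representation $\Pi$ of $\GL_2(F_w)\times\GL_2(F_{w^c})$, the element $z_\phi$ for $\GL_4$ acts on $\Ind_P^{\widetilde G}\Pi$ as $\Ind(z_\phi+z^\dagger_\phi)$. Here $z_\phi^\dagger$ is the central element for $\GL_2(F_{w^c})$ that acts on $\pi$ by $\tr\rec^T(\pi)^\dagger(\phi)$. Indeed, it suffices to check this identity on projective generators. They are torsion free, and in characteristic zero the identity is the compatibility of $\rec^T$ with parabolic induction.

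Consider the endomorphisms $A=\tr\rho(\phi)-z_\phi$ and $A^\dagger=\tr\rho^\dagger(\phi)-z^\dagger_\phi$ of $\bH(\sigma)$. Assume (G) for a moment. By the Chebotarev density theorem, the function $\pi\mapsto\tr r_\pi(\phi)$ lies in the Hecke algebra of $\widetilde H_n$. By (U1), (U3) and (U4) it acts as $z_\phi$. On the subquotient in Proposition~\ref{P:subq} it acts as $\tr(\rho\oplus\rho^\dagger)(\phi)$. Hence $A+A^\dagger=0$.

In general we apply this to $\bar\rho\chi$, with $\chi$ as in \S\ref{S:twist} and unramified at $w$ and $w^c$. We may enlarge $S$ by (H1). We get
\[
\chi(\Frob_w)A+\chi(\Frob_{w^c})^{-1}A^\dagger=0 .
\]
Using two characters for which $\chi(\Frob_w)\chi(\Frob_{w^c})$ equals $1$ and $-1$, we conclude that $A=0$.
\end{proof}

\subsection{Types for $\GL_4$}\label{S:GL4types}
We now fix a type $t=(\lambda,\tau,*)$ at $v$. We choose a smooth character $\eta$ of $\ZZ_p^\times$, also viewed as a character of inertia, and a smooth representation $\theta$ of $\GL_4(\ZZ_p)$, as follows.

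If $*=\crys$ and $\tau=\psi\oplus\psi$, take $\eta=\psi$ and $\theta=\psi\circ\det$.

If $*=\st$, take $\eta$ not contained in $\tau$ and with $\eta^2\neq\det\tau$. Take $\theta$ such that an irreducible smooth representation $\Pi$ of $\GL_4(\QQ_p)$ satisfies $\Hom_{\GL_4(\ZZ_p)}(\theta,\Pi)\neq0$ if and only if it has inertial type $\tau\oplus\eta\oplus\eta$. Such a $\theta$ is obtained by inducing a Bushnell--Kutzko type \cite{BK}.

\begin{lemma}\label{L:types}
The coinvariants $\theta_{U(\ZZ_p)}$ contain $(\eta\circ\det)\boxtimes\sigma^*(\tau)$.
\end{lemma}
\begin{proof}
This is clear if $*=\crys$. Otherwise extend $\eta$ to $\QQ_p^\times$. Let $\pi$ be an irreducible smooth representation of $\GL_2(\QQ_p)$. The Iwasawa decomposition gives
\[
\Hom_{\GL_4(\ZZ_p)}\big(\theta,\Ind_P^{\GL_4}((\eta\circ\det)\boxtimes\pi)\big)=\Hom_{\GL_2(\ZZ_p)^2}\big(\theta_{U(\ZZ_p)},(\eta\circ\det)\boxtimes\pi\big),
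\]
and this space is nonzero exactly when $\pi$ has inertial type $\tau$. Take $\pi$ of inertial type $\tau$, and a twist of the Steinberg representation if $\tau$ is scalar. Then $\theta_{U(\ZZ_p)}$ contains $(\eta\circ\det)\boxtimes\sigma_1$ for some irreducible $\sigma_1\subset\pi|_{\GL_2(\ZZ_p)}$. The same formula shows that $\sigma_1$ is typical for $\tau$. Hence $\sigma_1=\sigma^\st(\tau)$.
\end{proof}

\subsection{Two ideals}\label{S:ideals}
We say that a weight $\mu$ \emph{surrounds} $\lambda$ if
\[
\bh:=(3-\mu_2,\ \lambda_1+1,\ \lambda_2,\ 2-\mu_1)
\]
is strictly decreasing and satisfies \eqref{E:CTG}. Fix such a $\mu$. Fix a finite extension $\calK/\QQ_p$ over which $\tau$ and $\eta$ become trivial.

Call a $p$-adic representation of $G_v$ \emph{bounded} if its restriction to $G_\calK$ is semistable (crystalline if $*=\crys$) with Hodge--Tate weights in $[h_4,h_1]$. Call a finite $\ZZ_p[G_v]$-module bounded if it is a subquotient of a lattice in a bounded representation. A theorem of T.~Liu \cite{Liu} says that if $\Lambda$ is a $G_v$-lattice and every $\Lambda/p^m$ is bounded, then $\Lambda[1/p]$ is bounded. Bounded finite modules are stable under subquotients and direct sums. So by \cite{Ram} there is an ideal $\gothb\subset R_v$ such that a lift to a finite ring kills $\gothb$ if and only if it is bounded.

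Let $R^\ps$ be the universal deformation ring of the pseudocharacter $\tr(\bar\rho\oplus\bar\rho^\dagger)|_{G_v}$. A point $z:R^\ps\to\Qpbar$ gives a semisimple representation $r_z$. Let $Z$ be the set of $z$ for which $r_z$ is bounded, with Hodge--Tate weights $\bh$ and inertial type $\tau\oplus\eta\oplus\eta$. Put $\gothc=\bigcap_{z\in Z}\ker z$. The pseudocharacter $\tr(\rho\oplus\rho^\dagger)|_{G_v}$ defines a map $R^\ps\to R_v\widehat\otimes R_{\bar v}$.

Such quotients of pseudodeformation rings are studied in \cite{WE} and \cite{AHTW}. We only need the following fact about their points.

\begin{lemma}\label{L:closed}
Every $\Qpbar$-point of $A:=R^\ps/\gothc$ lies in $Z$.
\end{lemma}
\begin{proof}
For a point $z$ of $A$, let $I_z$ be the kernel of the action of $A[[G_v]]$ on $r_z$. It consists of the $x$ such that $z(\tr(xg))=0$ for all $g\in G_v$. By the definition of $\gothc$, it therefore contains $\bigcap_{z'\in Z}I_{z'}$. By compactness, every open ideal containing $I_z$ contains a finite intersection of ideals $I_{z'}$ with $z'\in Z$. The quotient of $A[[G_v]]$ by such an intersection is a lattice in a bounded representation. So $r_z$ is bounded, by Liu's theorem. In particular only finitely many Hodge--Tate weights and inertial types occur.

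Let $\mathcal U$ be an affinoid in the rigid generic fiber of $A$. After a finite surjective map and a blow-up $\mathcal U'\to\mathcal U$, the pseudocharacter is the trace of a representation on a vector bundle \cite[Lemma 7.8.11]{BCh}. In a family of de Rham representations with weights in a fixed interval over a reduced affinoid, the Hodge--Tate weights and the inertial type are locally constant \cite{BeC}. Since $\mathcal U'\to\mathcal U$ is proper and surjective, they are locally constant on $\mathcal U$.

The generic fiber of each irreducible component of $\Spec A$ is connected, by \cite[Lemma 7.3.5]{dJ} applied to its normalization. It also meets $Z$. The lemma follows.
\end{proof}

\begin{proposition}\label{P:shift}
Let $\mu$ surround $\lambda$. There is a lattice $L_\mu$ in the representation
\[
V_\mu:=\sigma(t)\otimes\big(W_\mu\otimes\eta\circ\det\big)
\]
of $K_v\times K_{\bar v}$ such that $\gothb$ and $\gothc$ annihilate $H(K,L_\mu)$ for all $S$ and $K$.
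\end{proposition}
\begin{proof}
Choose a lattice $\widetilde L\subset\widetilde W_\bh\otimes\theta^\vee$. By Lazard's comparison theorem,
\[
H^2(U(\ZZ_p),\widetilde L)[1/p]=H^2(\gothu,\widetilde W_\bh)\otimes(\theta_{U(\ZZ_p)})^\vee .
\]
The tuple \eqref{E:kostant} equals $(h_1,h_4,h_2,h_3)$, which is obtained from $\bh$ by a permutation of length $2$. With Lemma~\ref{L:types}, this shows that $V_\mu$ is a direct summand of the right hand side. Let $L_\mu$ be the image of $H^2(U(\ZZ_p),\widetilde L)$ in $V_\mu$.

By (H1) and \S\ref{S:twist} we may assume that $K=K(n)$ and that (G) holds. Let $T$ be the image of $R_S$ in $\End(H(K,L_\mu))$, and $\widetilde T$ the image of $\widetilde\TT^S$ in $\End(\widetilde H_n)$. By (U1) and (U3), $\widetilde T$ embeds in a finite product $\prod_\pi\Qpbar$, where each $\pi_v$ contains a constituent of $\theta$. By (U4), each $r_\pi|_{G_v}$ is bounded, and its trace is a point of $Z$. The traces of the $r_\pi$ form a pseudocharacter $D:G_{F,S}\to\widetilde T$. Proposition~\ref{P:subq} gives a map $\widetilde T\to T$ that takes $D$ to $\tr(\rho\oplus\rho^\dagger)$. Hence $\gothc$ maps to zero in $T$.

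For $\gothb$ we argue as in \cite[\S4.4]{ACC} and \cite{AC}. Let $B$ be the image of $\widetilde T[G_{F,S}]$ in $\prod_\pi\End(r_\pi)$. Under left multiplication by $G_v$, it is a lattice in a bounded representation. By (G) we have $\bar\rho\not\cong\bar\rho^\dagger$, so $\rho\oplus\rho^\dagger$ maps $T[G_{F,S}]$ onto $M_2(T)\times M_2(T)$. Suppose that $x\in\widetilde T[G_{F,S}]$ maps to zero in $B$. Then $D(xg)=0$ for all $g$, and so $\rho(x)=0$ by the nondegeneracy of the trace form. Thus $\rho$ makes $T^2$ a finitely generated $B$-module. All its finite quotients are therefore bounded, and $\gothb$ maps to zero in $T$.
\end{proof}

\section{Results on local-global compatibility}\label{Sec:5}

\subsection{The patching argument}\label{S:patch}
Fix $S$ and $K$, and let $s$ be the number of places of $F$ above $S$. Choose sets $Q_N$ as in Lemma~\ref{L:TW}, and put $R_N=R_{S\cup Q_N}$. For $w$ above $Q_N$, order the eigenvalues $\alpha_{w,1},\alpha_{w,2}$ of $\bar\rho(\Frob_w)$. Then $\rho|_{G_w}=\chi_{w,1}\oplus\chi_{w,2}$ over $R_N$, with $\chi_{w,i}(\Frob_w)\equiv\alpha_{w,i}$.

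Let $\Delta_w$ be the maximal $p$-quotient of the diagonal torus of $\GL_2(\calO_F/w)$, and put $\Delta_N=\prod_w\Delta_w$. The characters $\chi_{w,i}\circ\Art$ make $R_N$ an $\calO[\Delta_N]$-algebra. Let $K_N\subset K$ be obtained by replacing $K_w$, for each $w$ above $Q_N$, by the kernel of the map from the Iwahori subgroup to $\Delta_w$.

At this level there are commuting Hecke operators $t_{w,1}(a)$ and $t_{w,2}(a)$, multiplicative in $a\in F_w^\times$, which for units $a$ give the action of $\Delta_w$ \cite[\S2.2]{ACC}. For a uniformizer $a$, their sum is $z_{\Art(a)}$, and their product is $q_w$ times the action of the central element $a$. Let $H_N(\sigma)$ be the direct summand of $H(K_N,\sigma)$ on which $t_{w,i}(a)-\alpha_{w,i}$ is nilpotent modulo $\varpi$, for all $w$, $i$ and uniformizers $a$. It has the following properties.
\begin{enumerate}
\item[(a)] $H_N$ is right exact, and $H_N(\sigma)_{\Delta_N}\cong H(K,\sigma)$ as $R_N$-modules. More precisely, the corresponding summand of $R\Gamma(X_{K_N},\sigma)$ has derived $\Delta_N$-coinvariants $R\Gamma(X_K,\sigma)_\gothm$. This is the usual comparison of levels at Taylor--Wiles primes \cite[\S6.5]{ACC}.
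\item[(b)] $\Delta_N$ acts on $H_N(\sigma)$ through $R_N$. Indeed, let $a$ be a uniformizer. By Proposition~\ref{P:away} (applied to each $\sigma/\varpi^m$) and (H4), the characteristic polynomial of $\rho(\Art(a))$ is $(X-t_{w,1}(a))(X-t_{w,2}(a))$. Hensel's lemma gives $\chi_{w,i}(\Art(a))=t_{w,i}(a)$, and the uniformizers generate $F_w^\times$.
\item[(c)] Let $L$ be a locally algebraic lattice and $d=\dim_kH(K,L/\varpi)$. Then $H_N(L)$ is the cokernel of a $d\times d$ matrix over $\calO[\Delta_N]$. Indeed, the complex in (a) is perfect over $\calO[\Delta_N]$. By (H1) and (H5), its minimal model has rank $d$ in degrees $1$ and $2$ and is zero elsewhere.
\end{enumerate}

We add framings at the places above $S$. Thus $R_N^\square\cong R_N[[y_1,\dots,y_{4s-1}]]$, and $H_N^\square(\sigma)=H_N(\sigma)\otimes_{R_N}R_N^\square$. Put
\[
S_\infty=\calO[[\ZZ_p^{4r}]][[y_1,\dots,y_{4s-1}]],\qquad R_\infty=\Big(\widehat{\bigotimes}_{w\text{ above }S}R_w\Big)[[x_1,\dots,x_{4r-4}]],
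\]
and let $\gotha\subset S_\infty$ be the augmentation ideal. Choose surjections $\ZZ_p^{4r}\to\Delta_N$. By Lemma~\ref{L:TW}(2) and the Greenberg--Wiles formula, there are surjections $R_\infty\to R_N^\square$ of algebras over the local lifting rings \cite[\S6.2]{ACC}. Lift each map $S_\infty\to R_N^\square$ to $R_\infty$. For types $t$ and $t'$ put $R_\infty(t,t')=R_\infty/(J_v(t),J_{\bar v}(t'))$. If this ring is nonzero, then it is $\calO$-flat, and by \S\ref{S:types}
\begin{equation}\label{E:num}
\dim R_\infty(t,t')=1+4(s-2)+10+(4r-4)=\dim S_\infty-1 .
\end{equation}

We patch along a non-principal ultrafilter $\mathfrak F$ on the set of $N$, as in \cite{Sch2,GN}:
\[
M_\infty(\sigma):=\varprojlim_I\ \prod\nolimits_{\mathfrak F}H_N^\square(\sigma)/I .
\]
Here $I$ runs over the open ideals of $S_\infty$, and $\prod_{\mathfrak F}$ is the ultraproduct. For fixed $I$ the modules $H_N^\square(\sigma)/I$ have bounded cardinality. So $M_\infty$ is a right exact $\calO$-linear functor to finitely generated $S_\infty$-modules with an action of $R_\infty$. An element of $R_\infty$ that annihilates every $H_N^\square(\sigma)$ annihilates $M_\infty(\sigma)$.

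Taking limits along $\mathfrak F$, we obtain a map $S_\infty\to R_\infty$ and a surjection $R_\infty/\gotha\to R_S$. By (b), $S_\infty$ acts on $M_\infty(\sigma)$ through $R_\infty$. By (a),
\begin{equation}\label{E:spec}
M_\infty(\sigma)/\gotha\cong H(K,\sigma)
\end{equation}
as $R_\infty$-modules. By (c), if $L$ is a locally algebraic lattice, then $M_\infty(L)$ is the cokernel of a square matrix over $S_\infty$.

\begin{proposition}\label{P:flat}
For every locally algebraic lattice $L$, the module $M_\infty(L)$ is $\calO$-flat and has projective dimension at most one over $S_\infty$.
\end{proposition}
\begin{proof}
Every irreducible $k$-representation of $K_p$ has the form $W_{\lambda,\mu}/\varpi$. By Proposition~\ref{P:smith}, $M_\infty(W_{\lambda,\mu}/\varpi)$ is supported on $\Spec R_\infty(\lambda,\mu)/\varpi$. Its dimensions over $R_\infty$ and over $S_\infty$ agree, because it is finite over $S_\infty$. So by \eqref{E:num} it is a torsion module over the domain $S_\infty/\varpi$. By right exactness, the same is true of $M_\infty(L)/\varpi=M_\infty(L/\varpi)$.

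A square matrix presenting $M_\infty(L)$ therefore has nonzero determinant modulo $\varpi$. It is injective, and it remains injective modulo $\varpi$. This gives both assertions.
\end{proof}

\begin{proposition}\label{P:generic}
Let $t=(\lambda,\tau,*)$ be a type. Let $L$ be a lattice in a finite direct sum of representations $V_\mu$, where each $\mu$ surrounds $\lambda$. Then $J_v(t)$ annihilates $M_\infty(L)$, and hence $H(K,L)$.
\end{proposition}
\begin{proof}
By Proposition~\ref{P:flat}, $M_\infty(L)$ embeds in $M_\infty(L)[1/p]$, and the latter depends only on $L[1/p]$. So we may assume that $L$ is the lattice $L_\mu$ of Proposition~\ref{P:shift}. Let $T_\infty$ be the image of $R_\infty$ in $\End(M_\infty(L_\mu))$. It is $\calO$-flat, and $\gothb$ and $\gothc$ map to zero in it. It carries lifts $\rho_v$ and $\rho_{\bar v}$ of $\bar\rho|_{G_v}$ and $\bar\rho|_{G_{\bar v}}$. By (H4),
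\begin{equation}\label{E:det}
\det\rho_v(\Art(u))=u^{-(h_2+h_3)}\det\tau(\Art(u))\qquad\text{for }u\in\ZZ_p^\times .
\end{equation}

The ring $T_\infty$ embeds in the product of the quotients of $T_\infty[1/p]$ that are finite local $E$-algebras. Let $B$ be such a quotient. It suffices to show that $\rho_v\otimes B$ has type $t$. The image of $T_\infty$ in $B$ is a finite flat $\calO$-algebra in which $\gothb$ vanishes. By Liu's theorem $\rho_v\otimes B$ is bounded. In particular it is potentially semistable, and potentially crystalline if $*=\crys$. Its Hodge--Tate weights and inertial type are then those of its specialization $\rho_{v,x}$ at a point $x:B\to\Qpbar$.

By Lemma~\ref{L:closed}, the semisimplification of $\rho_{v,x}\oplus\rho_{\bar v,x}^\dagger$ has Hodge--Tate weights $\bh$ and inertial type $\tau\oplus\eta\oplus\eta$. So the weights of $\rho_{v,x}$ are two of the $h_i$, and their sum is $h_2+h_3$ by \eqref{E:det}. By \eqref{E:CTG} they are $\{h_2,h_3\}=\{\lambda_1+1,\lambda_2\}$. Likewise the inertial type of $\rho_{v,x}$ is a two-dimensional summand of $\tau\oplus\eta\oplus\eta$ with determinant $\det\tau$. By the choice of $\eta$ in \S\ref{S:GL4types}, it is $\tau$.

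The assertion about $H(K,L)$ follows from \eqref{E:spec}.
\end{proof}

The next lemma says that the weights surrounding $\lambda$ capture $\calO[[\GL_2(\ZZ_p)]]$, in the language of \cite{CDP}.

\begin{lemma}\label{L:capture}
Every open ideal of $\calO[[\GL_2(\ZZ_p)]]$ contains the annihilator of a finite direct sum of representations $W_\mu\otimes\eta\circ\det$, where each $\mu$ surrounds $\lambda$.
\end{lemma}
\begin{proof}
By twisting we may take $\eta=1$. By compactness, it suffices to show that the annihilators of these $W_\mu$ have zero intersection. Equivalently, the closed span $Y$ of their matrix coefficients should be the whole space of continuous functions $\GL_2(\ZZ_p)\to E$.

The function $f_\mu(g)=g_{11}^{\mu_1-\mu_2}\det(g)^{\mu_2}$ is a matrix coefficient of $W_\mu$. Let $\nu$ be any weight. For large $m$, the weight
\[
\mu^{(m)}=\big(\nu_1+2(p-1)p^m,\ \nu_2-(p-1)p^m\big)
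\]
surrounds $\lambda$. The functions $f_{\mu^{(m)}}$ converge uniformly to $1_\Omega f_\nu$, where $\Omega=\{g:g_{11}\in\ZZ_p^\times\}$. So $1_\Omega f_\nu\in Y$.

Both $Y$ and $\Omega$ are stable under left and right translation by $1+pM_2(\ZZ_p)$, which is Zariski dense in $\GL_2$. Hence $Y$ contains $1_\Omega f$ for every matrix coefficient $f$ of every $W_\nu$, and so for every regular function $f$ on $\GL_2$. Polynomials are dense in continuous functions, so $Y$ contains all continuous functions supported on $\Omega$. The translates of $\Omega$ cover $\GL_2(\ZZ_p)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
By symmetry we may take $w=v$. We have $H^i(X_K,\sigma)=\varprojlim_mH^i(X_K,\sigma/\varpi^m)$, so we may assume that $\sigma$ is finite.

By hypothesis, $\calO[[K_v]]$ acts on $\sigma$ through its image $A$ in $\End(\sigma(t))$. By Lemma~\ref{L:capture}, $\calO[[K_{\bar v}]]$ acts through its image $B$ in a finite product $\prod_\mu\End(W_\mu\otimes\eta\circ\det)$, where each $\mu$ surrounds $\lambda$. Thus $\sigma$ is a quotient of a finite direct sum $L$ of copies of $A\otimes_\calO B$. This $L$ is a lattice in a direct sum of representations $V_\mu$. By Proposition~\ref{P:generic} and (H1), $J_v(t)$ annihilates $H^2(X_K,\sigma)_\gothm$.

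For $H^1$, put $t^\vee=((-\lambda_2,-\lambda_1),\tau^\vee,*)$. Then $\sigma(t^\vee)=\sigma(t)^\vee$, and $\rho\mapsto\rho^\vee\epsilon^{-1}$ exchanges the types $t$ and $t^\vee$. The representation $\bar\rho^\vee\epsilon^{-1}$ also satisfies (TW). We apply the result for $H^2$ to $\bar\rho^\vee\epsilon^{-1}$, $t^\vee$ and $\sigma^\vee$. By (H2), $J_v(t)$ annihilates $H^1(X_K,\sigma)_\gothm$.\qed

\subsection{Proof of Theorem~\ref{T:RT}}
By (H5), $H(K,W_{\lambda,\mu})\neq0$. So $M=M_\infty(W_{\lambda,\mu})$ is nonzero. By Theorem~\ref{T:main} at the levels $K_N$, it is a module over $R_\infty(\lambda,\mu)$.

This ring is formally smooth over $\calO$. At $v$ and $\bar v$ this follows from Fontaine--Laffaille theory \cite[\S2.4.1]{CHT}. At the other places above $S$ it holds because $H^2(F_w,\ad\bar\rho)=0$, by local duality.

By Proposition~\ref{P:flat} and \eqref{E:num}, the depth of $M$ is at least $\dim R_\infty(\lambda,\mu)$. By the Auslander--Buchsbaum formula, $M$ is free over $R_\infty(\lambda,\mu)$. So by \eqref{E:spec}, $H(K,W_{\lambda,\mu})$ is free and nonzero over $R_\infty(\lambda,\mu)/\gotha$. This ring acts on it through the surjections
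\[
R_\infty(\lambda,\mu)/\gotha\longrightarrow R\longrightarrow\TT(K,W_{\lambda,\mu}),
\]
which must therefore be isomorphisms.\qed

\subsection{Proof of Theorem~\ref{T:Serre}}
Call a pair $(\sigma_v,\sigma_{\bar v})$ \emph{modular} if $H(K,\sigma_v\otimes\sigma_{\bar v})\neq0$. By \eqref{E:spec} this is equivalent to $M_\infty(\sigma_v\otimes\sigma_{\bar v})\neq0$. By Theorem~\ref{T:main}, every modular pair lies in $\mathcal W_v\times\mathcal W_{\bar v}$. By d\'evissage and (H5), some pair is modular. It remains to show that if $(\sigma_v,\sigma_{\bar v})=(W_\lambda/\varpi,W_\mu/\varpi)$ is modular and $\sigma_v'\in\mathcal W_v\setminus\{\sigma_v\}$, then $(\sigma_v',\sigma_{\bar v})$ is modular. The same argument applies at $\bar v$.

We use the following local results for generic $\bar\rho|_{G_v}$ \cite[\S3.5 and \S7]{EGS}. The scheme $\Spec R_v(\lambda)/\varpi$ is irreducible. There is a tame type $t$ of weight $(0,0)$ such that the reduction of $\sigma(t)$ has exactly the two constituents $\sigma_v$ and $\sigma_v'$, and $R_v(t)$ is a power series ring over $\calO[[x,y]]/(xy-p)$.

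Choose a lattice $L\subset\sigma(t)$ that surjects onto $\sigma_v$. Then $M=M_\infty(L\otimes W_\mu)$ is nonzero. It is a module over $R_\infty(t,\mu)$ by Theorem~\ref{T:main}. By Proposition~\ref{P:flat} and \eqref{E:num}, its support contains an irreducible component of $\Spec R_\infty(t,\mu)$. Since $R_v(t)$ is geometrically integral, this component is the spectrum of $R_v(t)\widehat\otimes_\calO R'$ for some $\calO$-flat $R'$ \cite[Lemma 3.3]{BLGHT}. Hence the support of $M/\varpi$ surjects onto $\Spec R_v(t)/\varpi$.

Suppose that $(\sigma'_v,\sigma_{\bar v})$ is not modular. Then $M/\varpi=M_\infty(\sigma_v\otimes\sigma_{\bar v})$ by right exactness, and this module is annihilated by $J_v(\lambda)$. So $\Spec R_v(t)/\varpi$ is contained, as a set, in $\Spec R_v(\lambda)/\varpi$. The first scheme has two components of dimension $5$, while the second is irreducible of dimension $5$. This is a contradiction.\qed

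\end{document}
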